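\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\bK}{\overline K}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\med}[1]{\langle #1\rangle}

\begin{document}

\title[The essential singularity of pinning models]{The essential singularity of disordered pinning models: sharp asymptotics and a non-universal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pinning model with IID disorder, built on a renewal process whose inter-arrival law decays like $(\log n)^a n^{-(1+\alpha)}$, with $\alpha>0$ and $a>-2(1+\alpha)$. We assume that the quenched critical point $h_c$ differs from the annealed one. This is known to hold at every disorder strength if $\alpha>1/2$, and for the $(1+1)$-dimensional wetting model. We prove that, as $\Delta\searrow0$, the free energy at $h_c+\Delta$ equals
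\[
\exp\big(-(\kappa+o(1))\Delta^{-\nu}\big),\qquad \nu=\frac{2}{1+\sqrt{9+4a/(1+\alpha)}},
\]
for some $\kappa\in(0,\infty)$. For $a=0$ we have $\nu=1/2$. This is the prediction of Tang--Chat\'e and Derrida--Retaux in its sharp form, for the original, non-hierarchical model. As $a$ varies, $\nu$ takes every value in $(0,1)$, so the exponent is not determined by $\alpha$. The proof shows that the tail exponent of the partition function, as a function of the length scale, follows a Kosterlitz--Thouless flow.
\end{abstract}

\maketitle

\section{Introduction}

Let a Markov chain start from a distinguished state $0$, and view its graph as a directed polymer. The returns to $0$ form a renewal process $\tau$, and we suppose that a return takes $n$ steps with probability $L(n)n^{-1-\alpha}$, where $L$ is slowly varying. A return at time $n$ is given the energy $\beta\omega_n+h$, with IID centered variables $\omega_n$. This is the disordered pinning model, which also describes the wetting of a random substrate and DNA denaturation \cite{G}. Its free energy $F(\beta,h)$ is zero for $h\le h_c(\beta)$ and positive for $h>h_c(\beta)$.

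For $\beta=0$ the free energy vanishes at $h_c$ with exponent $\max(1,1/\alpha)$, whatever $L$ is. According to the Harris criterion, weak disorder should preserve this behavior if $\alpha<1/2$ and destroy it if $\alpha>1/2$. The first statement was proved by Alexander \cite{A}, and by Toninelli \cite{T} with a replica-coupling method. In that regime the quenched and annealed critical points coincide. For $\alpha>1/2$ they differ \cite{DGLT,AZ}, and the marginal case $\alpha=1/2$ was settled in \cite{GLT,BL}. These works leave open what the new critical behavior is. To our knowledge, the best published result on this question is the smoothing inequality $F(\beta,h_c+\Delta)=O(\Delta^2)$ of \cite{GT}, extended in \cite{CdH}.

Physicists expect an essential singularity. Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted $\exp(-\kappa/\sqrt\Delta)$, while Monthus \cite{M} predicted $\exp(-\kappa/\Delta)$. The rigorous results closest to ours concern other models. For the hierarchical toy model of \cite{DR}, Chen, Dagard, Derrida, Hu, Lifshits and Shi \cite{CDDHLS} obtained $\exp(-\Delta^{-1/2+o(1)})$. Hu, Mallein and Pain \cite{HMP} analyzed an exactly solvable continuous-time version. Berger, Giacomin and Lacoin \cite{BGL} found essential singularities for the copolymer model with $\alpha=0$. All three works use an explicit knowledge of the critical point, which is not available here.

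This paper has two aims. The first is to prove the prediction of \cite{TC,DR} for the pinning model itself, including the existence of the constant $\kappa$, whenever $L$ tends to a constant at a logarithmic rate or faster and disorder shifts the critical point. The second is to show that the exponent $1/2$ is not universal. If $L(n)$ behaves like $(\log n)^a$, the exponent is an explicit function of $a/(1+\alpha)$, and it can be any number in $(0,1)$.

Our method is to damp the partition function at length $e^t$ and to follow its tail exponent as $t$ grows. We prove that this exponent and the weight of the excursions of length $e^t$ satisfy a pair of differential equations, up to summable errors. For $a=0$ these are the equations found heuristically in \cite{TC} and \cite[Eq.~(34)]{DR}. A convexity argument then relates their unstable direction to $h-h_c$, without locating $h_c$. Several tools are adapted from earlier work. The harmonic function and the change of measure follow Kesten's theory of random matrix products \cite{K}, and the contraction argument is Birkhoff's \cite{B}. The a priori bounds use the rare stretch strategy \cite{BG,GT} and the fractional moment criterion of \cite{DGLT}. The principle behind Lemma \ref{l:ladder}, that the partition function can only become large in a localized way, appears for directed polymers in the work of Junk and Lacoin \cite{JL}.

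\section{Model and results}

Let $\tau=\{0=\tau_0<\tau_1<\dots\}$ be a recurrent renewal process with law $\mathbf P$. We assume that $K(n):=\mathbf P(\tau_1=n)$ is positive for all $n\in\N$ and that, as $n\to\infty$,
\begin{equation}\label{eq:K}
K(n)=c_K\,\frac{(\log n)^a}{n^{1+\alpha}}\Big(1+O\big((\log n)^{-\eps_0}\big)\Big),
\end{equation}
where $\alpha,c_K,\eps_0>0$ and $a\in\mathbb R$. The variables $\omega_n$ are IID with law $\P$. They are centered, with unit variance and finite exponential moments. With $\delta_n=\ind_{n\in\tau}$, set
\[
Z_N=\mathbf E\Big(e^{\sum_{n=1}^N(\beta\omega_n+h)\delta_n}\delta_N\Big),\qquad F(\beta,h)=\lim_{N\to\infty}\frac1N\E\log Z_N .
\]
The limit also holds almost surely without the average, and $F$ is non-negative and convex in $h$ \cite[Chapter 4]{G}. The quenched critical point is $h_c(\beta)=\sup\{h:F(\beta,h)=0\}$, and the annealed one is $h_c^a(\beta)=-\log\E e^{\beta\omega_1}$. We work under the hypothesis
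\begin{equation}\label{eq:shift}
h_c(\beta)>h_c^a(\beta).
\end{equation}
It holds for every $\beta>0$ if $\alpha>1/2$, or if $\alpha=1/2$ and $a\le1/2$ \cite{DGLT,AZ,GLT,BL}. This includes the returns to zero of the one-dimensional simple random walk, for which $\alpha=1/2$ and $a=0$. If $\omega_1$ is unbounded above, it also holds for every $\alpha>0$ when $\beta$ is large \cite{T2}.

\begin{theorem}\label{th:main}
Assume \eqref{eq:K} with $a>-2(1+\alpha)$, and \eqref{eq:shift}. Then there exists $\kappa\in(0,\infty)$ such that
\begin{equation}\label{eq:main}
\lim_{\Delta\searrow0}\Delta^{\nu}\log F(\beta,h_c(\beta)+\Delta)=-\kappa,\qquad\text{where}\quad \nu=\frac2{1+\sqrt{9+4a/(1+\alpha)}} .
\end{equation}
In particular, if $a=0$ then $F(\beta,h_c(\beta)+\Delta)=\exp(-(\kappa+o(1))/\sqrt\Delta)$.
\end{theorem}

\begin{rem}
The exponent depends neither on $\beta$ nor on the law of $\omega_1$, but it does depend on the logarithmic factor in $K$. For instance, $K(n)\propto n^{-3}$ gives $\nu=1/2$, while $K(n)\propto(\log(n+1))^{12}n^{-3}$ gives $\nu=1/3$. Both homogeneous models have a first order transition. As $a\searrow-2(1+\alpha)$, $\nu$ approaches the value $1$ of \cite{M}. Exponents other than $1/2$ also appear in \cite{CDDHLS}, but there they are caused by heavy tails of the initial distribution.
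\end{rem}

Theorem \ref{th:main} will be deduced from a description of the fractional moments near criticality. Put
\[
\theta=\frac1{1+\alpha},\qquad v_*=2+a\theta>0,\qquad p=\frac1\nu>1,
\]
so that $p(p-1)=v_*$. We fix $\beta$ and drop it from the notation. For $0<z\le1$ let
\[
F_z(h)=\lim_{N\to\infty}\frac1{zN}\log\E Z_N^z .
\]
The limit exists by superadditivity. It is convex in $h$, non-decreasing in $z$, and at least $F(h)$. Define
\[
\gamma_t(h)=\sup\{z\in(0,1):F_z(h)<e^{-t}\},\qquad B(t,h)=\frac{\gamma_t(h)}\theta-1,
\]
with $\sup\emptyset=0$, and let $\mathcal T(h)=-\log F_\theta(h)\in(-\infty,\infty]$.

The function $B$ turns out to be governed by the system
\begin{equation}\label{eq:ode}
rV'(r)=V-W,\qquad rW'(r)=W(v_*-V).
\end{equation}
In the time $\log r$, the point $(v_*,v_*)$ is a saddle with eigenvalues $p$ and $1-p$. Let $(V,W)$ be the branch of its unstable manifold on which $V<v_*$. Along this branch $Y=\log(W/v_*)$ is positive and increasing, and it solves $\ddot Y=\dot Y+v_*(e^Y-1)$. Hence $V=v_*-\dot Y$ decreases, and $V\to-\infty$, $W\to\infty$ at a finite value of $r$. We fix the scale of $r$ by $V(1)=0$ and call $r_*>1$ the blow-up point. For some $c_*>0$,
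\begin{equation}\label{eq:Vexp}
V(r)=v_*-c_*r^p+O(r^{2p})\qquad\text{as } r\searrow0 .
\end{equation}
If $a=0$, then $V(r)=\pi r\cot(\pi r/2)$ and $r_*=2$.

\begin{theorem}\label{th:flow}
Under the assumptions of Theorem \ref{th:main}, $\mathcal T(h_c)=\infty$, and there are $\eps,\Delta_0,t_0>0$ such that
\begin{equation}\label{eq:flow}
tB(t,h)=V\big(t/\mathcal T(h)\big)+O(t^{-\eps}),
\end{equation}
uniformly over $h\in[h_c,h_c+\Delta_0]$ and $t_0\le t\le\mathcal T(h)$. Moreover,
\begin{equation}\label{eq:FT}
\log F(h)\sim r_*\log F_\theta(h)\qquad\text{as }h\searrow h_c .
\end{equation}
\end{theorem}

\begin{rem}
At $h=h_c$, \eqref{eq:flow} gives $\log F_z(h_c)\sim-v_*\theta/(z-\theta)$ as $z\searrow\theta$. The constants here and in \eqref{eq:FT} do not depend on the disorder. In contrast, we do not identify $\kappa$. Nor do we treat $a\le-2(1+\alpha)$, where \eqref{eq:ode} has no fixed point with $W>0$.
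\end{rem}

\section{Proofs}

Throughout, $h\in[h_c,h_c+1]$, $s=1+\alpha$, $\xi_n=e^{\beta\omega_n+h}$ and $\cF_n=\sigma(\omega_1,\dots,\omega_n)$. Positive constants $c,C,\eps$ depend only on $K$, $\beta$ and the law of $\omega_1$, and may change from line to line. Hypothesis \eqref{eq:shift} is used in the form $\E\xi_1\ge1+c$.

Sections \ref{s:ladder}--\ref{s:apriori} set up the tools and the a priori bounds. Section \ref{s:good} contains the estimates at a single large scale. We turn these into differential equations and prove Theorem \ref{th:flow} in Section \ref{s:flow}, and we deduce Theorem \ref{th:main} in Section \ref{s:main}.

\subsection{Sources and ladder times}\label{s:ladder}

Let $\bK(x)=\sup_{y\ge x}K(y)$. Then $K\le\bK\le C_0K$ for some $C_0$, and $\bK$ also satisfies \eqref{eq:K}. A \emph{source} is a bounded function $\ph:\N\to[0,\infty)$. Put $\ph_0=\ph$ and
\begin{equation}\label{eq:rec}
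Z_n[\ph]=\xi_n\ph_{n-1}(1),\qquad \ph_n(x)=\ph_{n-1}(x+1)+Z_n[\ph]K(x).
\end{equation}
Thus $\ph_n(x)=\ph(n+x)+\sum_{k\le n}Z_k[\ph]K(n+x-k)$. These quantities are linear and monotone in $\ph$, and $Z_n[K]$ is the partition function of Section 2. We write $Z_n$ for $Z_n[\ph]$ when the source is clear. For a damping rate $b\ge0$ let $R[\ph]=\sum_{n\ge1}Z_n[\ph]e^{-bn}$. Then
\begin{equation}\label{eq:markov}
R[\ph]=\sum_{k\le n}Z_ke^{-bk}+e^{-bn}R'[\ph_n],
\end{equation}
where $R'$ is computed in the environment $\omega_{n+1},\omega_{n+2},\dots$

A \emph{state} is a pair $(\ph,S_0)$ with $S_0>0$ and $\ph\le S_0\bK$. For a state we put $S_n=S_0+\sum_{k\le n}Z_k$, so that $(\ph_n,S_n)$ is again a state. For $m\le n$ and $M_n=\sum_{n-m<k\le n}Z_k$ we have the sharper bounds
\begin{equation}\label{eq:split}
\ph_n\le\ph(n+\cdot)+(S_n-S_0)\bK(m+\cdot)+M_n\bK,\qquad \ph_n\le S_n\bK(m+\cdot)+M_n\bK .
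\end{equation}
The term $M_n$ will always be handled by \emph{averaging}. If $n$ runs over $r$ consecutive integers not exceeding $N$, the average of $M_n$ is at most $(m/r)S_N$. For any random time $\sigma$, the average of $M_n\ind_{\sigma>n}$ is at most $(m/r)S_\sigma$. By Jensen's inequality, both bounds remain true when the two sides are raised to a power $z\le1$ inside the average.

\begin{lemma}\label{l:occ}
There is $b_0>0$ such that the following holds for $0\le b\le b_0$ and every source. Let $n_0$ be a stopping time, let $u>0$, and let $n_1$ be the first $n>n_0$ with $Z_ne^{-bn}>u$. Then
\[
\E\Big[\sum_{n_0<n<n_1}Z_ne^{-bn}\,\Big|\,\cF_{n_0}\Big]\le Cu .
\]
\end{lemma}

\begin{proof}
Choose $\Xi$, $j_0$ and $b_0$ such that $q:=\E[\xi_1\wedge\Xi]\sum_{j\le j_0}K(j)e^{-b_0j}\ge1+c$. Fix $N$ and set
\[
X_n=Z_ne^{-bn}\ind_{n_0<n<n_1\wedge N},\qquad Y_n=(\xi_n\wedge\Xi)\,\ind_{n\le n_1\wedge N}\sum_{j\le j_0}K(j)e^{-b_0j}X_{n-j}.
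\]
We have $Y_n\le X_n$ except at $n=n_1\wedge N$, where $Y_n\le\Xi u$. Hence $\sum Y_n\le\sum X_n+\Xi u$. Everything in $Y_n$ except $\xi_n$ is $\cF_{n-1}$-measurable, so
\[
\E\Big[\sum Y_n\,\Big|\,\cF_{n_0}\Big]\ge q\,\E\Big[\sum X_n-j_0u\,\Big|\,\cF_{n_0}\Big].
\]
Compare the two bounds and let $N\to\infty$.
\end{proof}

Given a state and $\eta\in(0,1/3]$, define the \emph{ladder times} by $\sigma_0=0$ and
\[
\sigma_{j+1}=\inf\{n>\sigma_j:\ Z_n\ge\eta S_n\text{ and }S_n\ge2S_{\sigma_j}\}.
\]
They do not depend on $b$, and they may be infinite, in which case $S_{\sigma_j}=S_\infty$. For $x>S_0$ let $\sigma(x)$ be the first ladder time at which $S_n\ge x$. At a finite ladder time $n\ge1$, the source $\ph_n/S_n$ belongs to
\[
\cS=\{\ph:\ \eta K\le\ph\le\bK\}.
\]
Sources in $\cS$, including $K$, are always taken with $S_0=1$.

\begin{lemma}\label{l:ladder}
If $\eta$ is small enough, then every state satisfies $\E S_{\sigma_1}\le CS_0$. Consequently $\E S_{\sigma_k}\le C^kS_0$ and $\E S_{\sigma(x)}\le Cx$.
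\end{lemma}

\begin{proof}
For $i\ge1$ let $n_i$ be the first time that $S_n\ge2^iS_0$. If $n_i<\sigma_1$, then $Z_{n_i}<\eta S_{n_i}$, and so $S_{n_i}\le\frac32 2^iS_0$. If $n_{i+1}<\sigma_1$, the terms $Z_n$ with $n_i<n\le n_{i+1}$ are therefore at most $3\eta2^iS_0$, and their sum is at least $2^{i-1}S_0$. By Lemma \ref{l:occ} with $b=0$, this has conditional probability at most $C\eta$ given $\cF_{n_i}$. Choose $\eta$ so that $C\eta\le1/4$. Then $\P(n_i<\sigma_1)\le4^{1-i}$, whence $\E S_{\sigma_1-1}\le CS_0$. Finally,
\[
\E\sum_{n\le\sigma_1}Z_n=\E\xi_1\;\E\sum_{n\le\sigma_1}\ph_{n-1}(1)\le\E\xi_1\Big(\sum_n\ph(n)+\E S_{\sigma_1-1}\Big)\le CS_0 .
\]
The consequences follow by conditioning at the ladder times. For the last one, note that $\sum_jS_{\sigma_j}\ind_{\sigma_j<\sigma(x)}\le2x$.
\end{proof}

We fix such an $\eta$ from now on.

\subsection{The tail exponent and the harmonic function}

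Take $b=e^{-T}$, and write
\[
\Psi^T_z(\ph)=\E R[\ph]^z,\qquad \Lambda^T_z=\Psi^T_z(K),\qquad\gamma=\gamma_T .
\]
We omit the index $T$ when no other scale is involved.

For $0<z<1$, we claim that $\Lambda_z<\infty$ if and only if $F_z<b$, and that this condition is open in $(z,h,b)$. If $F_z<b$, then $\Lambda_z\le\sum_ne^{-zbn}\E Z_n^z<\infty$. If $\Lambda_z<\infty$, then $e^{-bn}S_n$ tends to zero and is dominated by $1+R[K]$. Hence $\E(C_0e^{-bn}S_n)^z<1$ for some $n$. This inequality survives small changes of $(z,h,b)$. Inserted in \eqref{eq:markov}, with $K_n\le C_0S_nK$ and with truncated sums, it gives $\Lambda_z<\infty$, which forces $F_z\le b$. The claim follows.

Thus $\gamma_T(h)>z$ if and only if $F_z(h)<e^{-T}$, and $\gamma_T(h)$ is non-increasing and lower semicontinuous in $T$ and in $h$. If $0<\gamma<1$, then $\Lambda_z\to\infty$ as $z\nearrow\gamma$.

Since $\E\xi_1>1$ at $h_c$, we have $\E Z_k>1$ there for some $k$. By superadditivity, $F_{\theta_1}(h_c)>0$ for some $\theta_1\in(\theta,1)$. We fix $T_0$ such that $\gamma_T\le\theta_1$ and $e^{-T}\le b_0$ for all $T\ge T_0$. We call $T$ \emph{admissible} if $T\ge T_0$ and $\gamma_T\ge\theta/2$.

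\begin{lemma}\label{l:H}
Let $T$ be admissible. There is a function $H=H_T$ on sources which is monotone, countably subadditive and homogeneous of degree $\gamma$, with $H(K)=1$, such that $e^{-\gamma bn}H(\ph_n)$ is a martingale for every $\ph$. For $u>0$ and $0<z<\gamma$,
\begin{gather}
\P\Big(\sup_nZ_ne^{-bn}\ge u\Big)\le H(\ph)u^{-\gamma},\qquad \P(R[\ph]>u)\le CH(\ph)u^{-\gamma},\label{eq:tail}\\
\Psi_z(\ph)\le \frac{C\,H(\ph)^{z/\gamma}}{\gamma-z}.\label{eq:psi}
\end{gather}
\end{lemma}

\begin{proof}
By subadditivity of $x\mapsto x^z$,
\[
|\Psi_z(\ph)-\Psi_z(\ph')|\le C(1+\Lambda_z)\sum_x|\ph(x)-\ph'(x)|^ze^{-zbx}.
\]
So the functions $\Psi_z/\Lambda_z$, for $z$ near $\gamma$, are equicontinuous for the product topology on each uniformly bounded set of sources. Let $H$ be their limit along a subsequence $z\nearrow\gamma$. By \eqref{eq:markov}, the difference $\Psi_z(\ph)-\E[e^{-zbn}\Psi_z(\ph_n)]$ stays bounded as $z\nearrow\gamma$. Dividing by $\Lambda_z\to\infty$ gives the martingale property, by dominated convergence. The other listed properties pass to the limit.

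Since $\ph_n\ge Z_nK$, we have $H(\ph_n)\ge Z_n^\gamma$, and Doob's inequality gives the first bound in \eqref{eq:tail}. For the second, let $n_i$ be the first time that $Z_ne^{-bn}>2^{-i}u$, for $i\ge0$. On $\{n_0=\infty\}$ we have $R[\ph]=\sum_{i\ge1}\sum_{n_i\le n<n_{i-1}}Z_ne^{-bn}$. By Lemma \ref{l:occ}, the $i$-th inner sum has mean at most
\[
C2^{-i}u\,\P(n_i<\infty)\le C2^{-i(1-\gamma)}u^{1-\gamma}H(\ph).
\]
Sum over $i$, using $\gamma\le\theta_1$, and apply Markov's inequality. Integrating \eqref{eq:tail} gives \eqref{eq:psi}.
\end{proof}

The bound \eqref{eq:psi} is uniform in $T$, so monotone convergence shows that $\gamma_T$ is left-continuous as long as $T$ is admissible. It is right-continuous because it is non-increasing and lower semicontinuous.

For a state with $H(\ph)>0$, let $\Q_\ph$ be the law whose density on $\cF_n$ is $e^{-\gamma bn}H(\ph_n)/H(\ph)$. We have $H(\ph_n)\le CS_n^\gamma$. Therefore every stopping time $\sigma$ with $\E S_\sigma<\infty$ is finite $\Q_\ph$-almost surely, and the density on $\cF_\sigma$ is $\ind_{\sigma<\infty}e^{-\gamma b\sigma}H(\ph_\sigma)/H(\ph)$. Given $\cF_\sigma$, the shifted environment has law $\Q_{\ph_\sigma}$.

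On $\cS$ we have $c\le H\le C$. So for $\ph\in\cS$, Lemma \ref{l:ladder} gives $\E_\Q S_{\sigma_1}^{1-\gamma}\le C$ and $\Q(b\sigma_1>u)\le Ce^{-\gamma u}$. Iterating along the ladder, we obtain for $\ph\in\cS$
\begin{equation}\label{eq:Qmom}
\E_\Q S_{\sigma_k}^{1-\gamma}\le C^k,\qquad \E_\Q S_{\sigma(x)}^{1-\gamma}\le Cx^{1-\gamma},\qquad \E_\Q e^{\gamma b\sigma_k/2}\le C^k .
\end{equation}

\begin{lemma}\label{l:lower}
Let $T$ be admissible, $\theta/4\le z<\gamma$ and $x\ge2$. Then
\begin{equation}\label{eq:lower}
\Lambda_z\ge\frac c{\gamma-z},\qquad \P\Big(\max_{n\le Ce^T\log x}Z_n[K]\ge x\Big)\ge cx^{-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ph\in\cS$, and let $U$ be the last term of \eqref{eq:markov} at $n=\sigma_1$, with $U=0$ if $\sigma_1=\infty$. Then $R[\ph]-U\ge c\xi_1$, so $R[\ph]^z-U^z\ge c\xi_1R[\ph]^{z-1}$. By \eqref{eq:tail}, the right-hand side has mean at least $c$. With $g_*=\inf_\cS\Psi_z/H$, we get from \eqref{eq:Qmom}
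\[
\Psi_z(\ph)\ge c+g_*H(\ph)\,\E_\Q S_{\sigma_1}^{z-\gamma}\ge c+g_*H(\ph)\big(1-C(\gamma-z)\big).
\]
Divide by $H(\ph)$ and take the infimum. This gives $\Lambda_z\ge g_*\ge c/(\gamma-z)$.

For the second bound take the source $K$ and $\sigma=\sigma(x/\eta)$, so that $Z_\sigma\ge x$. By \eqref{eq:Qmom}, for a large constant $M$ and every $N$,
\[
\tfrac12\le\Q(S_\sigma\le Mx)\le C(Mx)^\gamma\big(\P(\sigma\le N)+e^{-\gamma bN}\big).
\]
Choose $N=Ce^T\log x$ with $C$ large.
\end{proof}

\subsection{A priori bounds}\label{s:apriori}

We write $Z_n[1]$ for the partition function with the constant source $1$, which allows any starting point.

\begin{lemma}\label{l:rare}
If $\P(\max_{n\le N}Z_n[1]\ge x)\ge q>0$, then
\[
F(h)\ge\frac qN\Big(\log\big(xK(\lceil N/q\rceil)\big)-C\Big).
\]
\end{lemma}

\begin{proof}
Cut $\N$ into blocks of length $N$, and select the blocks in which the translate of the event occurs. After an independent thinning, each block is selected with probability exactly $q$. The spacings $d_1,d_2,\dots$ between the indices of the selected blocks are geometric with mean $1/q$. Keep only the trajectories whose contacts lie in selected blocks and which visit each of them. The $i$-th selected block then contributes a factor of at least
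\[
xK((d_i+1)N)/C_0\ge c\,xK(\lceil N/q\rceil)(1+qd_i)^{-s-1}.
\]
Since $\E\log(1+qd_i)\le\log2$, the law of large numbers concludes the proof.
\end{proof}

Let $N_t=\lfloor t^2e^t\rfloor$ and $P_t=\P(\max_{n\le N_t}Z_n[1]\ge e^{st})$. Restart at the first time that $Z_n[1]\ge e^{st}$ and apply \eqref{eq:lower}. Since $s\gamma_t=1+B(t,h)$, we get for large admissible $t$ and $1\le y\le t$
\begin{equation}\label{eq:star}
\P\Big(\max_{n\le2N_t}Z_n[1]\ge e^{s(t+y)}\Big)\ge cP_t\,e^{-y(1+B(t,h))}.
\end{equation}

\begin{lemma}\label{l:apriori}
For $t$ large, $0\le B(t,h_c)\le(\log t)^2/t$. Moreover $P_t\ge\exp(-C(\log t)^3)$ for all $h\ge h_c$.
\end{lemma}

\begin{proof}
We work at $h=h_c$, which suffices because $P_t$ increases with $h$.

Suppose that $F_z>0$ for some $z<\theta$. Then $\E Z_n^z\ge e^{2c'n}$ for some $c'>0$ and all large $n$, while $\E Z_n\le e^{Cn}$. If we had $\P(Z_n\ge x)\le x^{-z}$ for all $x\ge e^{c'n}$, it would follow that $\E Z_n^z\le e^{c'n}+O(n)$. So $\P(Z_n\ge x)\ge x^{-z}$ for some $x\ge e^{c'n}$. As $sz<1$ and $Z_n\le Z_n[1]$, Lemma \ref{l:rare} gives $F(h_c)>0$ when $n$ is large, which is false. Hence $B(t,h_c)\ge0$.

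Next suppose that $B(t,h_c)>2\lambda:=(\log t)^2/t$, and put $z=\theta(1+\lambda)$. Let $r=\lfloor e^t\rfloor$ and $m=\lfloor rt^{-M}\rfloor$, with $M$ a large constant. For the source $K$, \eqref{eq:psi} gives $\E S_{2r}^z\le Ct$. By \eqref{eq:split} and averaging, some $n\in[r,2r)$ satisfies
\[
\vartheta:=\E\xi_1^z\sum_x\E K_n(x)^z\le Ct\Big(\sum_{x>m}\bK(x)^z+t^{-Mz}\sum_x\bK(x)^z\Big)\le t^C\big(m^{-\lambda/2}+t^{-Mz}\big),
\]
where $C$ does not depend on $M$. So $\vartheta<1$ for large $t$, and this remains true at some $h>h_c$. Decomposing at the first contact after time $n$ gives $\E S_N^z\le\E S_n^z+\vartheta\,\E S_N^z$ for every $N$. Thus $S_\infty<\infty$ and $F(h)=0$, a contradiction.

Finally, apply \eqref{eq:star} with $y=t$ in $\lfloor N_{2t}/(2N_t)\rfloor\ge e^t$ disjoint blocks. This gives $P_{2t}\ge cP_te^{-tB(t,h_c)}\ge cP_te^{-(\log t)^2}$. By \eqref{eq:lower}, $P_t$ is bounded below on a fixed interval $[t',2t']$ with $t'$ large. Iteration gives the claim.
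\end{proof}

\subsection{Estimates at a good scale}\label{s:good}

We write $B(t)$ for $B(t,h)$. A scale $T$ is \emph{good} if $B(T)\ge-T^{-9/10}$. Every scale below a good scale is good. In this section $T$ is good and large, and $b$, $\gamma$, $H$, $\Q$ refer to $T$. By Lemma \ref{l:apriori} and monotonicity, $|B(t)|\le CT^{-9/10}$ on $[T/4,T]$. Set
\[
\ell=T^{1/4},\qquad J(t)=H\big(K\ind_{(e^t,\infty)}\big),\qquad\chi(t)=\gamma_{t-10\ell}-\gamma+T^{-2}.
\]
Thus $\chi(t)\le CT^{-9/10}$ on $[T/2,T]$. The first lemma relates the weight $J$ of long jumps to the model damped at a smaller scale.

\begin{lemma}\label{l:fact}
For $t\in[T/3,T-2\ell]$, with the convention $1/\infty=0$,
\begin{equation}\label{eq:fact}
(1-CT^{-\eps})J(t+2\ell)-e^{-c\ell}\le\frac1{\Lambda^t_\gamma}\le(1+CT^{-\eps})J(t-4\ell)+e^{-c\ell}.
\end{equation}
For $t\in[T/2,T]$, $m\ge e^{t-6\ell}$ and $\ph\in\cS$,
\begin{equation}\label{eq:time}
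H\big(\bK(m+\cdot)\big)\le C\chi(t),\qquad\Q_\ph\big(\sigma_1>e^{t-3\ell}\big)\le C\chi(t).
\end{equation}
\end{lemma}

\begin{proof}
Take the source $K$ and $n=\lceil e^{t+\ell}\rceil$. By \eqref{eq:K},
\[
K_n\ge(1-CT^{-\eps})S_nK\ind_{(e^{t+2\ell},\infty)}.
\]
Since $bn\le2e^{-\ell}$, the martingale property gives $1\ge(1-CT^{-\eps})J(t+2\ell)\,\E S_n^\gamma$. For $z<\gamma$ close to $\gamma$, \eqref{eq:markov} at scale $t$ gives $\Lambda^t_z\le\E S_n^z\,(1+e^{-\ell}\Lambda^t_z)$. Hence $1/\E S_n^\gamma\le1/\Lambda_z^t+e^{-\ell}$. Letting $z\nearrow\gamma$ proves the first inequality in \eqref{eq:fact}.

For $m\ge e^{T/4}$, separating $x>me^{-\ell}$ from $x\le me^{-\ell}$ gives
\[
\bK(m+\cdot)\le(1+CT^{-\eps})K\ind_{(me^{-\ell},\infty)}+Ce^{-\ell}\bK,
\]
and therefore
\begin{equation}\label{eq:Kshift}
H\big(\bK(m+\cdot)\big)\le(1+CT^{-\eps})J(\log m-\ell)+e^{-c\ell}.
\end{equation}
Take $r=\lfloor e^{t-\ell}/2\rfloor$ and $m=\lfloor re^{-\ell}\rfloor$. Use \eqref{eq:split} in the inequality $1\le\E H(K_n)$ and average over $n\in[r,2r)$. This yields
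\[
1\le\E S_{2r}^\gamma\,\big(H(\bK(m+\cdot))+e^{-c\ell}\big).
\]
Also $\E S_{2r}^\gamma\le1+(1+2e^{-\ell})\Lambda^t_\gamma$, and $\Lambda^t_\gamma\ge cT^{9/10}$ by \eqref{eq:lower}. With \eqref{eq:Kshift}, this proves the second inequality in \eqref{eq:fact}.

By \eqref{eq:fact} and \eqref{eq:lower}, $J(t+2\ell)\le C(\gamma_t-\gamma)+e^{-c\ell}$. Together with \eqref{eq:Kshift}, this gives the first bound in \eqref{eq:time}. For the second, take $r=\lfloor e^{t-3\ell}/2\rfloor$ and $m=\lfloor re^{-\ell}\rfloor$. For $n\in[r,2r)$ the probability is at most $C\,\E[H(\ph_n);\sigma_1>n]$. By \eqref{eq:split}, averaging and Lemma \ref{l:ladder}, it is therefore at most $CH(\bK(m+\cdot))+e^{-c\ell}$.
\end{proof}

Below, $\lambda=\gamma-z$ will be restricted to the range
\begin{equation}\label{eq:range}
\exp(-T^{1/5})\le\lambda\le T^{-3/4}.
\end{equation}

\begin{lemma}\label{l:ratio}
Uniformly over $\ph\in\cS$, $T'\in[T/2,T]$ and $\lambda$ as in \eqref{eq:range},
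\[
H_{T'}(\ph)=H(\ph)\big(1+O(\ell\chi(T'))\big),\qquad\Psi_z(\ph)=\Lambda_zH(\ph)\big(1+O(\ell\lambda)\big).
\]
\end{lemma}

\begin{proof}
Let $k=\lceil\ell\rceil$. We use, for all $\ph\in\cS$ at once, the $k$-th ladder time $\sigma$ of the source $K$. The symbols $S_\sigma$ and $\Q$ refer to that source, and $\psi=K_\sigma/S_\sigma\in\cS$.

Consider the smallest interval containing all the ratios $\ph_n(x)/K_n(x)$, $x\in\N$. At $n=0$ it lies in $[\eta,C_0]$, and by \eqref{eq:rec} these intervals are nested. At a ladder time the term $Z_n[K]K(x)$ is at least a fraction $\eta/C_0$ of $K_n(x)$, and for this term the ratio does not depend on $x$. So the length of the interval shrinks by a factor $1-\eta/C_0$. Consequently, on $\{\sigma<\infty\}$,
\[
\ph_\sigma=u_\ph K_\sigma\big(1+O(e^{-c\ell})\big)\qquad\text{with a random }u_\ph\in[\eta,C_0].
\]
By optional stopping, $H(\ph)=(1+O(e^{-c\ell}))\,\E_\Q u_\ph^\gamma$.

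In the first case let $f=H_{T'}$, $z=\gamma_{T'}$, $b'=e^{-T'}$ and $\delta=\ell\chi(T')$. In the second let $f=\Psi_z$, $b'=b$ and $\delta=\ell\lambda$. In both cases
\[
f(\ph)=\E\big[e^{-zb'\sigma}f(\ph_\sigma);\sigma<\infty\big]+D(\ph).
\]
In the first case $D=0$. In the second, \eqref{eq:markov} gives $0\le D(\ph)\le C\,\E\min(R[K],S_\sigma)^z$. For a large constant $M$, we have $\E\min(R[K],e^{M\ell})^z\le C\ell$ by \eqref{eq:tail}, and $\E[S_\sigma^z;S_\sigma>e^{M\ell}]\le1$ by Lemma \ref{l:ladder}. Thus $D(\ph)\le C\ell\le C\delta f(\ph)$, by \eqref{eq:lower}. With $g=f/H$ on $\cS$, we obtain
\[
f(\ph)=(1+O(\delta))\,\E_\Q\big[u_\ph^\gamma\,\Theta\,g(\psi)\big],\qquad\Theta=e^{(\gamma b-zb')\sigma}S_\sigma^{z-\gamma}.
\]

We check that $\E_\Q|\Theta-1|\le C\delta$. By \eqref{eq:Qmom} and Jensen's inequality, $\E_\Q|S_\sigma^{z-\gamma}-1|\le Ck|z-\gamma|$. In the second case, the same reasoning gives $\E_\Q e^{\lambda b\sigma}-1\le Ck\lambda$. In the first case $0\le zb'-\gamma b\le b'$, and \eqref{eq:time} gives $\E_\Q(1-e^{-b'\sigma})\le ke^{-3\ell}+Ck\chi(T')$. It follows that
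\[
g(\ph)=\frac{\E_\Q[u_\ph^\gamma\,g(\psi)]}{\E_\Q[u_\ph^\gamma]}+O\big(\delta\sup_\cS g\big).
\]
The weights $u_\ph^\gamma/\E_\Q u_\ph^\gamma$ are bounded below by a constant $c_1>0$. So the oscillation of $g$ on $\cS$ satisfies $\operatorname{osc}g\le(1-c_1)\operatorname{osc}g+C\delta\sup g$. Since $\sup g\le Cg(K)$, we conclude that $g=g(K)(1+O(\delta))$.
\end{proof}

\begin{lemma}\label{l:pole}
There is $\rho(T)=\rho(T,h)\in[c,C]$ such that, for $\lambda$ as in \eqref{eq:range},
\[
\Lambda^T_z=\frac{\rho(T)}{\gamma_T-z}\big(1+O(T^{-1/4})\big).
\]
Moreover $\rho(t)=\rho(T)(1+O(T^{-\eps}))$ for $t\in[T/2,T]$.
\end{lemma}

\begin{proof}
Take the source $K$, and let $y=\sqrt T$ and $\sigma=\sigma(e^y)$. This time is reached in at most $2y$ ladder steps. From any source in $\cS$, \eqref{eq:time} and the bound $\Q(b\sigma_1>u)\le Ce^{-\gamma u}$ give $\E_\Q e^{b\sigma_1/\ell}\le1+C\chi(T)$. As $y\chi(T)\le1$, we get $\E_\Q e^{b\sigma/\ell}\le C$. Also $\E_\Q\log S_\sigma\le y+C$, by \eqref{eq:Qmom}.

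Let $U$ be the last term of \eqref{eq:markov} at $n=\sigma$, with $U=0$ if $\sigma=\infty$, and write $R=R[K]$. By Lemma \ref{l:ratio} and Jensen's inequality,
\[
\E U^z=\Lambda_z(1+O(\ell\lambda))\,\E_\Q\big[e^{\lambda b\sigma}S_\sigma^{-\lambda}\big]=\Lambda_z(1+O(\ell\lambda))\,e^{-\lambda y}.
\]
Since $\ell/y$ and $\lambda y$ are at most $T^{-1/4}$,
\[
\Lambda_z\,\lambda y\big(1+O(T^{-1/4})\big)=\E[R^z-U^z]=\int_0^\infty zu^{z-1}\,\P(U\le u<R)\,du .
\]
The range $u\le1$ contributes at most $1$. Let $M=1/(1-\theta_1)$. The range $u\ge e^{My}$ contributes at most $e^{-y}\E[R-U]\le e^{-y}\E S_\sigma\le C$. In between, $zu^{z-1}=\gamma u^{\gamma-1}(1+O(\lambda y))$. The first claim therefore holds with
\[
\rho(T)=\frac1y\int_1^{e^{My}}\gamma u^{\gamma-1}\,\P(U\le u<R)\,du,
\]
which lies in $[c,C]$ by \eqref{eq:psi} and \eqref{eq:lower}.

For the second claim take $z=\gamma-T^{-3/4}/2$, $r=\lfloor e^{t-\ell}/2\rfloor$ and $m=\lfloor re^{-\ell}\rfloor$. By \eqref{eq:markov}, \eqref{eq:split} and averaging over $n\in[r,2r)$,
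\[
\Lambda^t_z\le\Lambda^T_z\le\E S_{2r}^z\Big(1+\Psi^T_z\big(\bK(m+\cdot)\big)+e^{-c\ell}\Lambda^T_z\Big).
\]
Here $\E S^z_{2r}\le1+(1+2e^{-\ell})\Lambda^t_z$. By \eqref{eq:psi} and \eqref{eq:time}, $\Psi^T_z(\bK(m+\cdot))\le CT^{3/4-9/10}$. So $\Lambda^T_z/\Lambda^t_z=1+O(T^{-3/20})$. The same estimate holds for $(\gamma_t-z)/(\gamma-z)$, and the first claim, applied at the scales $t$ and $T$, concludes the proof.
\end{proof}

It remains to study sources spread over a long window. For $t\in[T-7\sqrt T,\,T-\sqrt T/2]$ let
\[
r=\lfloor e^t\rfloor,\qquad I=\ind_{[1,r]},\qquad\widehat K(t)=c_Kt^ae^{-st},\qquad A_T(t)=\widehat K(t)^{\gamma_T}H_T(I).
\]
One may think of $A_T(t)$ as the weight of the jumps of length of order $e^t$.

\begin{lemma}\label{l:window}
For such $t$ the following statements hold.
\begin{enumerate}
\item[(a)] $\exp(-C(\log T)^3)\le A_T(t)\le C$.
\item[(b)] If $t+\sqrt T/2\le T'\le T$, then $A_{T'}(t)=A_T(t)\big(1+O(\ell\chi(t))\big)$.
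\item[(c)] If the source $\ph$ equals $c_i$ on the block $(ir,(i+1)r]$ for each $i\ge0$, then
\[
\big(1-C\sqrt T\chi(t)\big)\sum_{i\le e^{10\sqrt T}}c_i^\gamma e^{-\gamma bir}\le\frac{H(\ph)}{H(I)}\le\sum_{i\ge0}c_i^\gamma e^{-\gamma bir}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We regard $I$ as a state with $S_0=1/\bK(r)$, which is of order $1/\widehat K(t)$.

The upper bound in (a) follows from $I\le S_0\bK$. For the lower bound let $t'=t-2\log t$, so that $N_{t'}\le r$. By \eqref{eq:tail}, $H(I)\ge cP_{t'}e^{s\gamma t'}$, and Lemma \ref{l:apriori} applies. In particular, any error of size $e^{-c\ell}S_0^\gamma$ is also at most $e^{-c'\ell}H(I)$ for some $c'>0$.

We next prove that, with $r'=\lfloor re^{-\ell}\rfloor$,
\begin{equation}\label{eq:first}
\Q_I(S_{\sigma_1}>e^\ell S_0)\le e^{-c\ell},\qquad\Q_I(\sigma_1>r-r')\le C\ell\chi(t).
\end{equation}
By Lemma \ref{l:ladder}, $\E[S_{\sigma_1}^\gamma;S_{\sigma_1}>e^\ell S_0]\le e^{-c\ell}S_0^\gamma$, which gives the first bound. For the second, take $n\in(r-2r',r-r']$ and $m=\lfloor r'e^{-\ell}\rfloor$. By \eqref{eq:split} and \eqref{eq:time},
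\[
H(I_n)\le H(\ind_{[1,2r']})+C(S_n-S_0)^\gamma\chi(t)+CM_n^\gamma .
\]
We take the expectation on $\{\sigma_1>n\}$ and average over $n$. The first term is at most $C\bK(2r')^{-\gamma}\le e^{-c\ell}S_0^\gamma$, and the last one also contributes at most $e^{-c\ell}S_0^\gamma$. For the middle term we use $S_n-S_0\le2R[I]$. By \eqref{eq:tail} and (a),
\[
\E\big[(S_n-S_0)^\gamma;\sigma_1>n\big]\le\E\min\big(2R[I],e^\ell S_0\big)^\gamma+e^{-c\ell}S_0^\gamma\le C\ell H(I).
\]
This proves \eqref{eq:first}.

For (b), let $\mathcal E=\{\sigma_1\le r,\ S_{\sigma_1}\le e^\ell S_0\}$ and $\psi=I_{\sigma_1}/S_{\sigma_1}$. By \eqref{eq:first},
\[
A_T(t)=\big(1+O(\ell\chi(t))\big)\,\E\Big[e^{-\gamma b\sigma_1}\big(\widehat K(t)S_{\sigma_1}\big)^\gamma H(\psi);\mathcal E\Big].
\]
The same formula holds at the scale $T'$, with the same $\mathcal E$ and $\psi$. On $\mathcal E$ the two damping factors are $1-O(e^{-\sqrt T/2})$, and $|\log(\widehat K(t)S_{\sigma_1})|\le C\ell$. By Lemma \ref{l:ratio}, the two integrands agree up to a factor $1+O(\ell\chi(t))$.

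The upper bound in (c) is subadditivity, since translating a source by $n$ multiplies $H$ by $e^{-\gamma bn}$. For the lower bound let $\sigma=\sigma_j$ be the $j$-th ladder time of $I$, with $j=\lceil M\sqrt T\rceil$. By \eqref{eq:first} and \eqref{eq:time},
\[
\Q_I(\sigma>r)\le C\ell\chi(t)+j\sup_{\psi\in\cS}\Q_\psi(\sigma_1>r'/j)\le C\sqrt T\chi(t).
\]
On the other hand, $H(I)\ge c(2^jS_0)^\gamma\,\P(\sigma\le r)$. By (a), $\P(\sigma\le r)\le e^{-20\sqrt T}$ if the constant $M$ is large.

Let $\sigma^{(i)}$ be the time $\sigma$ computed in the environment shifted by $ir$. The events $\{\sigma^{(i)}\le r\}$ depend on disjoint blocks. Let $i$ be the first index for which such an event occurs, and stop the martingale of $\ph$ at time $ir+\sigma^{(i)}$. At that time, by monotonicity, the evolved source $\ph_{ir+\sigma^{(i)}}$ dominates $c_i$ times the copy of $I_\sigma$ built in block $i$. Therefore
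\[
H(\ph)\ge\sum_i\P(\sigma>r)^i\,c_i^\gamma e^{-\gamma bir}\,H(I)\,\Q_I(\sigma\le r),
\]
and (c) follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:flow}}\label{s:flow}

Let $T_*=T_*(h)$ be the supremum of the good scales. By Lemma \ref{l:apriori}, $T_*(h_c)=\infty$. Monotonicity and lower semicontinuity give $B(t,h)\nearrow B(t,h_c)$ as $h\searrow h_c$, so $T_*(h)\to\infty$. If $T_*$ is finite, then $B(T_*)=-T_*^{-9/10}$ by continuity.

\medskip
\emph{The flow equations.}
Fix a large $t_0$, take $h$ close to $h_c$, and let $t_{j+1}=t_j+\sqrt{t_j}$. If $T_*<\infty$, stop this sequence and lengthen its last step so that it ends exactly at $T_*$. All steps then lie in $[\sqrt{t_j},3\sqrt{t_j}]$. Let $\widetilde B$ be the piecewise linear interpolation of $B$ on this grid, and put $A_j=A_{t_{j+1}}(t_j)$.

Apply Lemma \ref{l:window} with $T=t_{j+2}$ and $t=t_j$. Part (b) compares $A_j$ with $A_T(t_j)$. Part (c) gives
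\[
H\big(\ind_{[1,e^{t_{j+1}}]}\big)=e^{t_{j+1}-t_j}H\big(\ind_{[1,e^{t_j}]}\big)\big(1+O(\sqrt T\chi(t_j))\big).
\]
Since $s\gamma=1+B(T)$, we find for $j\ge1$
\begin{align}
\log\frac{A_{j+1}}{A_j}&=-B(T)(t_{j+1}-t_j)+a\gamma\log\frac{t_{j+1}}{t_j}+O\big(\sqrt T\chi(t_j)\big)\notag\\
&=\int_{t_j}^{t_{j+1}}\Big(\frac{a\theta}t-\widetilde B(t)\Big)dt+O\Big(\sqrt{t_j}\,\big(B(t_{j-1})-B(t_{j+2})\big)+t_j^{-7/5}\Big).\label{eq:flowA}
\end{align}
Telescoping on each dyadic range shows that the errors with indices $\ge j$ add up to $O(t_j^{-2/5})$.

Now let $T=t_{j+1}$ with $j\ge2$, and use blocks of length $r=\lfloor e^{t_{j-1}}\rfloor$. Let $|t'-t_j|\le4\ell$. On the $i$-th block, if $e^{t'}-r\le ir\le e^{10\sqrt T}r$, then \eqref{eq:K} gives
\[
K^\gamma=\widehat K(t_{j-1})^\gamma\,i^{-1}\big(1+O(T^{-\eps})\big).
\]
The later blocks are negligible because of the damping. By Lemma \ref{l:window}(c),
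\[
J(t')=\big(1+O(T^{-\eps})\big)A_T(t_{j-1})\sum_{ir>e^{t'}}\frac{e^{-\gamma bir}}i=\big(1+O(T^{-\eps})\big)(t_{j+1}-t_j)A_j .
\]
In the last step we used that the sum is $T-t'+O(1)$, and that $A_T(t_{j-1})/A_j=1+O(T^{-2/5})$ by the computation leading to \eqref{eq:flowA}.

By \eqref{eq:fact} and Lemma \ref{l:window}(a), the quantity $1/\Lambda^{t_j}_\gamma$ has the same asymptotics. In particular \eqref{eq:psi} and \eqref{eq:lower} give $\gamma_{t_j}-\gamma\ge\exp(-C(\log T)^3)$. So Lemma \ref{l:pole} applies at the scale $t_j$ with $z=\gamma$, and it yields
\begin{equation}\label{eq:flowB}
B(t_j)-B(t_{j+1})=\theta^{-1}\rho(t_j)A_j\,(t_{j+1}-t_j)\big(1+O(t_j^{-\eps})\big).
\end{equation}

By \eqref{eq:flowA} and the last statement of Lemma \ref{l:pole}, there is a positive solution $\widetilde A$ of $\widetilde A'=\widetilde A\,(a\theta/t-\widetilde B)$ such that $\widetilde A(t_j)=\theta^{-1}\rho(t_j)A_j(1+O(t_j^{-\eps}))$ for all $j\ge1$. Then \eqref{eq:flowB} reads $\widetilde B'=-\widetilde A\,(1+O(t^{-\eps}))$. Put $v=t\widetilde B$ and $w=t^2\widetilde A$, and let a dot denote differentiation in $u=\log t$. On $[\log t_2,\log T_*]$ we have, uniformly in $h$,
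\begin{equation}\label{eq:pert}
\dot v=v-w\big(1+O(e^{-\eps u})\big),\qquad\dot w=w(v_*-v),\qquad tB(t)=v+O(wt^{-1/2}).
\end{equation}
The function $Y=\log(w/v_*)$ satisfies $\dot Y=v_*-v$ and
\begin{equation}\label{eq:Y}
\ddot Y=\dot Y+v_*\Big(e^Y\big(1+O(e^{-\eps u})\big)-1\Big).
\end{equation}

\medskip
\emph{The critical trajectory.}
At $h=h_c$, Lemma \ref{l:apriori} gives $|\dot Y|\le Cu^2$. So \eqref{eq:Y} can be integrated from infinity:
\begin{equation}\label{eq:Yint}
\dot Y(u)=-v_*\int_u^\infty e^{u-u'}\Big(e^{Y(u')}\big(1+O(e^{-\eps u'})\big)-1\Big)du'.
\end{equation}
Fix $\zeta>0$. If $Y\ge\zeta$ and $\dot Y\ge0$ at some large time, then \eqref{eq:Y} makes $\dot Y$ grow exponentially, which is impossible. The case $Y\le-\zeta$, $\dot Y\le0$ is excluded in the same way. Thus, at large times, $Y$ cannot leave $(-\zeta,\zeta)$. It must enter this interval, since otherwise \eqref{eq:Yint} would push it toward zero at a speed bounded below. Hence $Y\to0$, and $\dot Y\to0$ by \eqref{eq:Yint}. That is, $(v,w)\to(v_*,v_*)$.

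In particular $B(t,h_c)>0$ for all $t$. Since $B(t,h)>0$ if and only if $t<\mathcal T(h)$, we get $\mathcal T(h_c)=\infty$.

\medskip
\emph{Nearly critical trajectories.}
By the unstable manifold theorem, there are smooth coordinates $(X_1,X_2)$ near the saddle in which \eqref{eq:pert} becomes
\[
\dot X_1=f(X_1)+O\big(|X_2|+e^{-\eps u}\big),\qquad\dot X_2=\big(1-p+O(|X|)\big)X_2+O(e^{-\eps u}),
\]
with $f(x)=px+O(x^2)$. Fix a small square around the saddle in these coordinates, and assume $\eps<(p-1)/2$.

For fixed $j$ we have $B(t_j,h)\to B(t_j,h_c)$ as $h\searrow h_c$. By \eqref{eq:flowB}, the values of $B$ on the grid determine $w(t_j)$ up to a factor $1+O(t_j^{-\eps})$. So there is a large $u_0$ such that, for $h$ close to $h_c$, the trajectory lies well inside the square at time $u_0$. For the same reason, its exit time $u_1(h)$ tends to infinity as $h\searrow h_c$.

Until $u_1$, the second equation gives $X_2=O(e^{-\eps u})$. Compare $X_1$, backwards in time, with the solution of $\dot x=f(x)$ that agrees with it at $u_1$, or with the zero solution if $u_1=\infty$. Since $f'\ge p/2$ in the square, the difference is $O(e^{-\eps u})$. So, up to time $u_1$, the trajectory stays within $O(e^{-\eps u})$ of an exact solution of \eqref{eq:ode} on the unstable manifold. At $h=h_c$ this proves \eqref{eq:flow}.

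Let $h>h_c$. Then $F_\theta(h)\ge F(h)>0$, so $B(t,h)$ cannot stay positive. Also $v=-T_*^{1/10}$ at $t=T_*$ if $T_*$ is finite. Therefore the trajectory leaves the square before time $\log T_*$. Since $B(t,h)\le B(t,h_c)$, it leaves along the branch $v<v_*$. The exact solution is thus $(V,W)(t/\widehat T)$, for some $\widehat T$ of order $e^{u_1}$.

Fix $r\in(1,r_*)$. By Gronwall's lemma, for $h$ close to $h_c$ the trajectory follows this solution, with error $O(t^{-\eps})$, up to $t=r\widehat T$, and in particular $T_*>r\widehat T$. As $V'(1)<0$, we get $\mathcal T(h)=\widehat T(1+O(\widehat T^{-\eps}))$, and \eqref{eq:flow} follows.

If $r$ is close to $r_*$, then at $t=r\widehat T$ we have $\dot Y>0$, and the value $Y_0$ of $Y$ is as large as we wish. From then on \eqref{eq:Y} gives $\ddot Y\ge v_*e^Y/4$. The solution can therefore continue only for a further time $O(e^{-Y_0/2})$. Hence $T_*$ is finite, and
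\begin{equation}\label{eq:Tstar}
T_*(h)\sim r_*\mathcal T(h)\qquad\text{as }h\searrow h_c .
\end{equation}

\medskip
\emph{The free energy.}
Write $T=T_*(h)$. Since $\gamma_T>0$, we have $F(h)<e^{-T}$. For a lower bound we use \eqref{eq:star} at the scale $T$, with $y=T^{19/20}$ and $B(T)=-T^{-9/10}$. In view of Lemma \ref{l:apriori}, Lemma \ref{l:rare} applies with
\[
N=2N_T,\qquad x=e^{s(T+y)},\qquad q=\exp\big(-y+T^{1/20}-C(\log T)^3\big).
\]
Here $\log(xK(\lceil N/q\rceil))\ge sT^{1/20}-C(\log T)^3\to\infty$. Hence $F(h)\ge q/N=e^{-T(1+o(1))}$. Together with \eqref{eq:Tstar}, this proves \eqref{eq:FT}.\qed

\subsection{Proof of Theorem \ref{th:main}}\label{s:main}

The function $F_\theta$ is convex, vanishes at $h_c$ and is positive to the right of $h_c$. So for large $t$ there is a unique $\Delta(t)>0$ with $\mathcal T(h_c+\Delta(t))=t$, and $\Delta(t)$ decreases to zero. By \eqref{eq:FT}, it suffices to show that $t^p\Delta(t)$ has a limit in $(0,\infty)$. For $M\ge1$ put
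\[
U_t(M)=\Delta(Mt)/\Delta(t)\in(0,1].
\]

\medskip
\emph{A crude bound.}
Split $R[K]=\sum_nR^{(n)}$ according to the number $n$ of contacts, with damping at scale $t$. At $h=h_c$ we have $\E R^{(n)}\le C^n$. For $\theta/2\le z<\theta$, we also have
\[
\E(R^{(n)})^z\le e^{-z\Delta(t)n}\Lambda^t_z(h_c+\Delta(t)),
\]
and the right-hand side is finite. By H\"older's inequality, the moments of $R^{(n)}$ of order $z+c\Delta(t)$ are summable in $n$. Hence $\gamma_t(h_c)\ge\theta+c\Delta(t)$, and \eqref{eq:flow} gives $\Delta(t)\le C/t$. It follows that
\begin{equation}\label{eq:half}
U_t(3)\le1/2
\end{equation}
holds for some arbitrarily large values of $t$.

\medskip
\emph{Smooth observables.}
For $j=1,2$ and $\zeta\in[0,1]$ let
\[
z_j=\theta(1-j/t),\qquad h=h_c+\zeta\Delta(t),\qquad g_{j,t}(\zeta)=t^{-1}\Lambda^t_{z_j}(h).
\]
By Lemma \ref{l:pole} and \eqref{eq:flow},
\begin{equation}\label{eq:g}
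g_{j,t}(\zeta)=\frac{\rho(t,h)}{\theta\big(j+V(t/\mathcal T(h))\big)}+O(t^{-\eps})\in[c,C].
\end{equation}
Note that $t/\mathcal T(h)$ equals $1/M$ at $\zeta=U_t(M)$, and equals $0$ at $\zeta=0$.

We claim that $\rho(t,h)$ tends to a constant $\rho_c>0$ as $t\to\infty$, uniformly in $\zeta$. Indeed, Lemma \ref{l:pole} gives $\rho(t,h)=\rho(t',h)+O(t'^{-\eps})$ for $t'\le t$. For fixed $t'$, \eqref{eq:g} and the continuity of $g_{1,t'}$ at zero give $\limsup_{h\searrow h_c}|\rho(t',h)-\rho(t',h_c)|\le Ct'^{-\eps}$. The claim follows.

Write $R_\zeta$ for $R[K]$ at $h=h_c+\zeta\Delta(t)$. Let $\med\cdot_\zeta$ be the associated Gibbs average, and let $\mathcal N$ be the number of contacts multiplied by $\Delta(t)$. Then $R_{\zeta+\zeta'}=R_\zeta\med{e^{\zeta'\mathcal N}}_\zeta$. With $z=z_j$, the function $R_\zeta^z$ is increasing and convex in $\zeta$. Its first two derivatives are bounded by $R_\zeta^z(1+\med{\mathcal N^2}_\zeta)$. Since $(1+\log x)^2$ is concave on $[1,\infty)$,
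\[
\med{\mathcal N^2}_\zeta\le4\big(1+\log\med{e^{\mathcal N/2}}_\zeta\big)^2\le C\med{e^{\mathcal N/2}}_\zeta^z .
\]
For $\zeta\le1/2$ the two derivatives are thus at most $CR_1^z$, and \eqref{eq:g} gives
\begin{equation}\label{eq:C2}
|g_{j,t}'|+|g_{j,t}''|\le C\qquad\text{on }[0,1/2].
\end{equation}

We also need a lower bound on the derivative at zero. By H\"older's inequality,
\[
\med{e^{\mathcal N/2}}_0-1\le\med{\mathcal Ne^{\mathcal N/2}}_0\le C\med{\mathcal N}_0^{1/4}\med{e^{\mathcal N}}_0^{3/4}.
\]
Hence $R_{1/2}^z-R_0^z\le C(R_0^z\med{\mathcal N}_0^z)^{1/4}(R_1^z)^{3/4}$. Take expectations, use H\"older's inequality again, and note that $\E[R_0^z\med{\mathcal N}_0^z]\le(\E[R_0^z\med{\mathcal N}_0])^z(\E R_0^z)^{1-z}$. This gives
\begin{equation}\label{eq:nondeg}
g_{j,t}(1/2)-g_{j,t}(0)\le C\,g_{j,t}'(0)^{z/4}.
\end{equation}

\medskip
\emph{A first bound on the exponent.}
Write $g=g_{1,t}$ and $G(r)=\rho_c/(\theta(1+V(r)))$. The function $G$ is strictly increasing on $[0,1]$, and $G(r)-G(0)=c_1r^p+O(r^{2p})$ with $c_1>0$, by \eqref{eq:Vexp}. By \eqref{eq:g}, as $t\to\infty$,
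\[
g(U_t(M))-g(0)=G(1/M)-G(0)+o(1),\qquad\text{uniformly in }M\ge1 .
\]

Suppose that $t$ is large and satisfies \eqref{eq:half}. Then $g(1/2)-g(0)\ge c$, so $g'(0)\ge c$ by \eqref{eq:nondeg}. Convexity now gives $U_t(M)\le CM^{-p}+o(1)$. For large $M$, Taylor's formula and \eqref{eq:C2} then give
\[
g'(0)\,U_t(M)=c_1M^{-p}+O(M^{-2p})+o(1).
\]
Fix a large constant $M_1$. For $M\in[M_1,M_1^2]$ and $t$ large enough, we obtain
\[
U_{Mt}(3)=\frac{U_t(3M)}{U_t(M)}\le3^{-p+1/10}<\frac12 .
\]
So \eqref{eq:half} propagates from $t$ to $[M_1t,M_1^2t]$, and by iteration to $[M_1t,\infty)$. Therefore $U_t(3)\le3^{-p+1/10}$ for all large $t$, and
\begin{equation}\label{eq:U}
U_t(M)\le CM^{-p+1/10}\qquad\text{for all large $t$ and all }M\ge1 .
\end{equation}

\medskip
\emph{Convergence.}
Let $f_t=g_{1,t}/g_{2,t}$. In this ratio the factor $\rho(t,h)$ of \eqref{eq:g} cancels. By \eqref{eq:Vexp} there is $c_2>0$ such that
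\[
f_t(U_t(M))-f_t(0)=c_2M^{-p}+O\big(M^{-2p}+t^{-\eps}\big).
\]
By \eqref{eq:g} and \eqref{eq:C2}, $|f_t''|\le C$ on $[0,1/2]$. Using \eqref{eq:U}, we get for large $M$
\[
f_t'(0)\,U_t(M)=c_2M^{-p}\Big(1+O\big(M^{-p+1/5}+M^pt^{-\eps}\big)\Big).
\]
Let $\eps_1=\eps/(4p)$ and take $M\in[t^{\eps_1},t^{2\eps_1}]$. The relative error is then $O(t^{-\eps'})$ for some $\eps'>0$, and $f_t'(0)$ does not depend on $M$. This shows that the oscillation of $\log(T^p\Delta(T))$ over $T\in[t^{1+\eps_1},t^{1+2\eps_1}]$ is $O(t^{-\eps'})$.

Cover a half-line by a chain of such intervals, each beginning where the previous one ends. The oscillations are summable, so $T^p\Delta(T)$ converges to some $\kappa_0\in(0,\infty)$. Equivalently, $\mathcal T(h_c+\Delta)\sim(\kappa_0/\Delta)^{1/p}$. By \eqref{eq:FT}, the limit \eqref{eq:main} holds with $\kappa=r_*\kappa_0^{1/p}$.\qed

\end{document}
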